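\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\n}{\nabla}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\title[Sadovskii flows with a vortex sheet]{Ground state solutions to the Prandtl--Batchelor problem: Sadovskii flows with a vortex sheet}
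\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Sadovskii flow is a steady Euler flow in which an eddy of uniform vorticity, attached to the axis of symmetry, is separated from an irrotational stream by a vortex sheet. Sadovskii computed a one-parameter family of such flows in 1971. To our knowledge, existence has been proved only when the sheet is absent. We show, in the plane and for the axisymmetric analogue in space, that a flow with normalized Bernoulli jump $\Lambda>0$ exists if and only if $\Lambda<1$. The sheet that we construct is a smooth symmetric graph which meets the axis in two cusps. The energy of the problem is discontinuous and unbounded from below. We minimize it on the Poho\v{z}aev set of a dilation that preserves the velocity, adapting the method used by Mederski and Zeng for the Born--Infeld--Choquard equation.
\end{abstract}

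\maketitle

\section{Introduction}

Steady flows at high Reynolds number often contain eddies, that is, regions of closed streamlines. Prandtl and Batchelor \cite{Bat1} observed that the vorticity of a plane eddy becomes constant as the viscosity tends to zero. In an axisymmetric eddy it becomes proportional to the distance from the axis. Batchelor \cite{Bat2} then proposed a model of the wake in which a vortex sheet separates such an eddy from the surrounding irrotational stream.

The basic flow of this kind is a free eddy in a uniform stream. Let $N=2$ for plane flow and $N=3$ for axisymmetric flow, and put
\[
k:=N-2,\qquad \Pi:=\{z=(x,y):y>0\},\qquad \cL u:=\operatorname{div}(y^{-k}\n u),\qquad Y:=\frac{y^{k+1}}{k+1},
\]
where $y$ is the distance from the axis of symmetry. A stream function $u$ has velocity $V=y^{-k}(u_y,-u_x)$ and vorticity $-\cL u$. In particular $Y$ is the uniform stream. One looks for $u$ and for an eddy $E\subset\Pi$ such that
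\begin{equation}\label{eq}
\begin{cases}
\cL u=0,\quad u>0 &\text{in }\Pi\setminus\overline E,\\
\cL u=y^k,\quad u<0 &\text{in }E,\\
|\n u^+|^2-|\n u^-|^2=\Lambda y^{2k} &\text{on }\Gamma:=\partial E\cap\Pi,\\
u=0 &\text{on }\Gamma\cup\partial\Pi,\\
V\to(1,0) &\text{as }|z|\to\infty .
\end{cases}
\end{equation}
Here $u=u^+-u^-$, and on $\Gamma$ the gradients $\n u^+$ and $\n u^-$ are limits from outside and from inside the eddy. The speed at infinity and the strength of the vorticity are normalized by the choice of units. The third line says that the pressure is continuous across $\Gamma$ while the Bernoulli constant drops by $\Lambda/2$.

By a \emph{Sadovskii flow} we mean a solution of \eqref{eq} such that
\[
E=\{(x,y):|x|<a,\ 0<y<f(x)\},\qquad 0<a<\infty,
\]
where $f\in\cC([-a,a])$ is smooth and positive in $(-a,a)$ and $f(\pm a)=0$, the function $u\in\cC(\overline\Pi)$ is smooth up to $\Gamma$ from each side, and $V$ is bounded.

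For $\Lambda=0$ there is no sheet. If $N=3$, the solution is Hill's spherical vortex \cite{Hill}, which is unique by a theorem of Amick and Fraenkel \cite{AF}. If $N=2$, one obtains a touching pair of vortex patches. Its existence was established only recently, by Huang and Tong \cite{HT} and by Choi, Jeong and Sim \cite{CJS}. See \cite{ACJSW} for other vorticity profiles and for stability.

For $\Lambda>0$, Childress \cite{Chi} gave a formal theory of slender eddies. Sadovskii \cite{Sad} computed a one-parameter family of plane solutions, which was recomputed by Moore, Saffman and Tanveer \cite{MST}. These flows enter the asymptotic theories of the steady wake behind a bluff body \cite{Smi,Che}. On the rigorous side, Acker \cite{Ack} constructed convex Prandtl--Batchelor eddies in the interior of bounded convex domains. De Silva, Ferrari and Salsa \cite{DFS1,DFS2}, with this model among their motivations, developed a local regularity theory for given solutions. We know of no existence proof for \eqref{eq} with any $\Lambda>0$, in either dimension.

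To describe the variational structure, write $u=Y-\psi$. Let $X$ be the completion of $\cC_0^\infty(\Pi)$ in the norm $\|\psi\|^2:=\int_\Pi y^{-k}|\n\psi|^2\,dz$. Formally, solutions of \eqref{eq} are critical points of
\[
\cI(\psi):=\frac12\cQ(\psi)-\cF(\psi),
\]
where
\[
\cQ(\psi):=\|\psi\|^2-\Lambda\cA(\psi),\qquad
\cA(\psi):=\int_{\{\psi\ge Y\}}y^k\,dz,\qquad
\cF(\psi):=\int_\Pi y^k(\psi-Y)^+\,dz .
\]
This energy is unbounded from below, so the minimization theory of Alt, Caffarelli and Friedman \cite{AC,ACF} does not produce an eddy. The term $\cA$ is discontinuous, so the usual minimax theorems do not apply either. Jerison and Perera \cite{JP} met both difficulties in a superlinear problem on a bounded domain, with a jump of the opposite sign, and used smoothing and a Nehari constraint. In \eqref{eq} the domain is also unbounded, and the free boundary has to reach the fixed one.

We borrow our approach from Mederski and Zeng \cite{MZ}, who build on Bieganowski, Ikoma and Mederski \cite{BIM}. The Born--Infeld energies of those papers are not differentiable, but they are smooth along the orbits of the dilation $tu(\cdot/t)$, which does not change the values of the gradient. One minimizes on the corresponding Poho\v{z}aev set, and then recovers the equation by dilating each competitor back onto that set. In our problem the gradient is the velocity, and the same role is played by
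\begin{equation}\label{scaling}
\psi_t(z):=t^{N-1}\psi(z/t),\qquad \cQ(\psi_t)=t^N\cQ(\psi),\qquad \cF(\psi_t)=t^{2N-1}\cF(\psi).
\end{equation}
This dilation fixes $Y$, and for $N=2$ it is exactly the one in \cite{MZ}. It leads to the \emph{Poho\v{z}aev functional}, the \emph{Poho\v{z}aev set} and the \emph{ground state level}
\[
\cP(\psi):=\frac N2\cQ(\psi)-(2N-1)\cF(\psi),\qquad
\cM:=\{\psi\in X\setminus\{0\}:\cP(\psi)=0\},\qquad c_\Lambda:=\inf_{\cM}\cI .
\]
A minimizer for $c_\Lambda$ is called a \emph{ground state}. The abstract lemma of \cite{MZ} requires the nonsmooth part of the energy to be convex, which fails here. The projection onto $\cM$ is still available. It shows that a ground state minimizes $\cI$ on all of $X$ up to a quadratic error (Lemma \ref{lem:critical}), and this is enough for the regularity theory of free boundaries.

The main theorem determines all positive Bernoulli jumps that occur.

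\begin{theorem}\label{thm:existence}
Let $N\in\{2,3\}$ and $\Lambda>0$. A Sadovskii flow exists if and only if $\Lambda<1$. For $0<\Lambda<1$ the level $c_\Lambda$ is positive, and it is attained at a function $\psi_\Lambda$ such that $Y-\psi_\Lambda$ is a Sadovskii flow.
\end{theorem}

The second theorem describes these flows.

\begin{theorem}\label{thm:shape}
Let $0<\Lambda<1$. The ground state $\psi_\Lambda$ can be chosen even in $x$ and with the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item The profile $f$ is even, $f'<0$ on $(0,a)$, and the eddy ends in cusps: $f(x)=o(a-x)$ as $x\to a^-$.
\item Extend $V$ and $p:=-\frac12|V|^2+(u-\frac\Lambda2)\one_E$ to $\R^N$ by symmetry. Then
\[
\operatorname{div}(V\otimes V)+\n p=0,\qquad \operatorname{div}V=0\qquad\text{in }\mathcal D'(\R^N).
\]
The velocity is bounded and $V=e_1+O(|z|^{-N})$ at infinity. The jump of the tangential velocity across the sheet is bounded below by a positive constant.
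\end{enumerate}
\end{theorem}

The last theorem shows that the flows range from slender eddies to the vortices without a sheet.

\begin{theorem}\label{thm:limits}
\begin{enumerate}[label={\rm(\roman*)}]
\item Every Sadovskii flow with $0<\Lambda<1$ satisfies
\[
\frac{\max f}{a+\max f}\le C(1-\Lambda)^{1/N},
\]
where $C$ is an absolute constant.
\item If $\Lambda_n\to0^+$, then a subsequence of the ground states $\psi_{\Lambda_n}$ constructed below converges in $X$ to a nonzero weak solution of $-\cL\psi=y^k\one_{\{\psi>Y\}}$. For $N=3$ the limit is Hill's vortex.
\end{enumerate}
\end{theorem}

We do not address uniqueness, continuous dependence on $\Lambda$, or the exact order of the cusps.

Section \ref{sec:prelim} contains the basic estimates and the nonexistence result. Section \ref{sec:compact} restores compactness by two symmetrizations, and Section \ref{sec:existence} solves the minimization problem on $\cM$. In Section \ref{sec:regularity} we prove that the free boundary is smooth. In Section \ref{sec:shape} we determine its shape and complete the proofs of Theorems \ref{thm:existence} and \ref{thm:shape}. Theorem \ref{thm:limits} is proved in Section \ref{sec:limits}. The two regularity theorems that we quote are stated in Appendix \ref{app}.

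\section{Preliminaries}\label{sec:prelim}

Integrals are over $\Pi$ unless another domain is shown, and $C,c$ denote positive constants that may change from line to line. We set
\[
\theta:=\frac N{2N-1}\in\Big(\frac12,1\Big),\qquad q:=\frac{2(N+2)}N .
\]

We use the change of unknown of Ni \cite{Ni}; see also \cite{AF}. For $\psi\in X$ we always write $w:=\psi/Y$, and we regard $w$ also as a function of $\xi=(x,\xi')\in\R\times\R^{N+1}$ with $y=|\xi'|$. Since $\cL Y=0$, a direct computation gives
\begin{equation}\label{Ni}
\cL(Yw)=y^{-k}Y\Delta_\xi w,\qquad \Delta_\xi w=w_{xx}+w_{yy}+\frac Nyw_y,\qquad
\|\psi\|^2=\frac1{(k+1)^2}\int y^N|\n w|^2\,dz .
\end{equation}
The axis $\{\xi'=0\}$ has zero capacity. Hence $\psi\mapsto w$ maps $X$ onto the space of functions in $D^{1,2}(\R^{N+2})$ that depend only on $(x,y)$. The inequalities of Hardy and Sobolev read
\begin{equation}\label{HS}
\int y^kw^2\,dz\le C\|\psi\|^2,\qquad \int y^N|w|^q\,dz\le C\|\psi\|^q .
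\end{equation}

The condition $\Lambda<1$ enters the variational problem through the following lemma.

\begin{lemma}\label{lem:basic}
Let $0\le\Lambda<1$ and $\psi\in X$. Then
\begin{equation}\label{split}
\cQ(\psi)=\|(\psi-Y)^+\|^2+\int\Big(y^{-k}|\n\min\{\psi,Y\}|^2-\Lambda y^k\one_{\{\psi\ge Y\}}\Big)dz,
\end{equation}
and the last integrand is nonnegative. Moreover,
\begin{equation}\label{coercive}
(1-\Lambda)\|\psi\|^2\le\cQ(\psi)\le\|\psi\|^2,\qquad \cF(\psi)^\theta\le C\|\psi\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{Ni} to $w=(w-1)^++\min\{w,1\}$. This gives
\[
\|\psi\|^2=\|(\psi-Y)^+\|^2+\|\min\{\psi,Y\}\|^2 .
\]
Almost everywhere on $\{\psi\ge Y\}$ we have $y^{-k}|\n\min\{\psi,Y\}|^2=y^{-k}|\n Y|^2=y^k$. This proves the assertions about \eqref{split}. It also gives $\cA(\psi)\le\|\psi\|^2$, and hence the bounds for $\cQ$.

Next, $(k+1)\cF(\psi)=\int y^{2k+1}(w-1)^+dz$. If $N=3$, this is at most $\int y^3|w|^{10/3}dz$. If $N=2$, it is at most
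\[
\int y|w|^3\,dz\le\Big(\int w^2\,dz\Big)^{1/2}\Big(\int y^2w^4\,dz\Big)^{1/2}.
\]
In both cases \eqref{HS} gives $\cF(\psi)\le C\|\psi\|^{2/\theta}$.
\end{proof}

The same condition is necessary. This is seen at an end point of the eddy.

\begin{lemma}\label{lem:endpoint}
Let $u$ be a Sadovskii flow with $\Lambda>0$. Then $W:=u^+/Y$ extends to a bounded subharmonic function on $\R^{N+2}$. Its value $\ell$ at the point $\xi_0=(a,0)$ satisfies
\begin{equation}\label{endpoint}
\sqrt\Lambda\le\ell<1,\qquad \lim_{\rho\to0}\rho^{-N-2}\int_{\{|\xi-\xi_0|<\rho\}}|W-\ell|\,d\xi=0 .
\end{equation}
\end{lemma}

\begin{proof}
Integrating $u_y=y^kV_1$ from the axis, we see that $W$ is bounded and tends to $1$ at infinity. Off the axis, $W$ is continuous, nonnegative, and harmonic where it is positive. So it is subharmonic there. The axis is a polar set, and therefore $W$ extends to a subharmonic function whose values on the axis are its upper limits. Since $W=0$ in $E$, the strong maximum principle gives $W<1$ everywhere. On the ball $\{|\xi-\xi_0|<\rho\}$ we have $W\le\ell+o(1)$, while the mean of $W$ is at least $\ell$. This proves the limit in \eqref{endpoint}. In the half-space $\{x>a\}$ the function $W$ is harmonic, so the mean value property also gives
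\begin{equation}\label{axislimit}
W(x,0)\to\ell\qquad\text{as }x\to a^+ .
\end{equation}

It remains to bound $\ell$ from below. Fix $\chi\in\cC_0^\infty(1,2)$ with $\chi\ge0$ and $\int_1^2\chi=1$. For $0<\rho<a$ let $\vp(z):=\chi(|z-(a,0)|/\rho)$. Then $|\vp_y|\le C\rho^{-2}y$ and $|\cL\vp|\le C\rho^{-2}y^{-k}$. Apply Green's formula in $\{u>0,\ y>\eps\}$ and let $\eps\to0$. We get
\begin{equation}\label{Green}
\int u^+\cL\vp\,dz=\int_\Gamma y^{-k}|\n u^+|\,\vp\,ds+\int_a^\infty W(x,0)\vp(x,0)\,dx .
\end{equation}
In the same way $\int Y\cL\vp\,dz=\int_\R\vp(x,0)\,dx=2\rho$. The bounded functions $W(a+\rho x,\rho y)$ converge to $\ell$ locally in measure. Hence the left side of \eqref{Green} equals $2\ell\rho+o(\rho)$. By \eqref{axislimit}, the last term equals $\ell\rho+o(\rho)$. The curve $\Gamma$ joins $(a,0)$ to $(-a,0)$, so $\int_\Gamma\vp\,ds\ge\rho$. Finally, $y^{-k}|\n u^+|\ge\sqrt\Lambda$ on $\Gamma$. Dividing \eqref{Green} by $\rho$ and letting $\rho\to0$, we obtain $\ell\ge\sqrt\Lambda$.
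\end{proof}

\begin{corollary}\label{cor:nonexistence}
There is no Sadovskii flow with $\Lambda\ge1$.
\end{corollary}

\section{Symmetrization and compactness}\label{sec:compact}

In this section and the next one, $0\le\Lambda<1$. Let $X^\sharp$ be the set of $\psi\in X$ for which $w$ is nonnegative, even in $x$, and nonincreasing both in $|x|$ and in $y$. This set is convex, closed, and invariant under \eqref{scaling}. For $\psi\in X^\sharp$, restricting the second integral in \eqref{HS} to $(0,|x|)\times(0,y)$ gives
\begin{equation}\label{decay}
w(x,y)^q\,|x|\,y^{N+1}\le C\|\psi\|^q .
\end{equation}
The monotonicity in $y$ is what will attach the eddy to the axis.

\begin{lemma}\label{lem:symm}
For every $\psi\in X$ there is $\psi^\sharp\in X^\sharp$ with $\cQ(\psi^\sharp)\le\cQ(\psi)$ and $\cF(\psi^\sharp)\ge\cF(\psi)$.
\end{lemma}

\begin{proof}
Up to constant factors, $\|\psi\|^2$, $\cA(\psi)$ and $\cF(\psi)$ are equal to
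\[
\int_{\R^{N+2}}|\n w|^2\,d\xi,\qquad \int_{\R^{N+2}}|\xi'|^{-2}\one_{\{w\ge1\}}\,d\xi,\qquad \int_{\R^{N+2}}|\xi'|^{k-1}(w-1)^+\,d\xi .
\]
First replace $w$ by $w^+$. Then take the symmetric decreasing rearrangement in $\xi'\in\R^{N+1}$ for each fixed $x$. The first integral does not increase, by the P\'olya--Szeg\H{o} inequality for Steiner symmetrization in any codimension \cite{BS}. The other two do not decrease, by the Hardy--Littlewood inequality, because both weights are nonincreasing in $|\xi'|$.

Finally take the symmetric decreasing rearrangement in $x$ for each fixed $\xi'$. The first integral again does not increase, and the other two are unchanged. Rearrangement preserves order, so the monotonicity in $y$ is kept.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $\psi_n\in X^\sharp$ and $\psi_n\rightharpoonup\psi$ in $X$. Then $\psi\in X^\sharp$,
\[
\cF(\psi_n)\to\cF(\psi)\qquad\text{and}\qquad \cQ(\psi)\le\liminf_{n\to\infty}\cQ(\psi_n).
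\]
\end{lemma}

\begin{proof}
The set $X^\sharp$ is weakly closed. We have $w_n\to w$ in $L^2_{\rm loc}(\Pi)$, and we may assume convergence almost everywhere. By \eqref{HS},
\[
\int_{\{y<\delta\}}y^{2k+1}(w_n-1)^+dz\le\delta^{k+1}\int y^kw_n^2\,dz\le C\delta^{k+1}.
\]
By \eqref{decay}, the set $\{x:w_n(x,y)>1\}$ is a centered interval of length $d_n(y)\le Cy^{-k-3}$. Since
\[
\int_\R(w_n-1)^+dx\le d_n(y)^{3/2}\|\partial_xw_n(\cdot,y)\|_{L^2(\R)},
\]
the Cauchy--Schwarz inequality gives
\[
\int_{\{y>R\}}y^{2k+1}(w_n-1)^+dz\le C\|\psi_n\|\Big(\int_R^\infty y^{3k}d_n(y)^3\,dy\Big)^{1/2}\le CR^{-4}.
\]
The same bounds hold for $w$. In the strip $\{\delta\le y\le R\}$, all the sets $\{w_n>1\}$ and $\{w>1\}$ lie in one compact rectangle. Hence $\cF(\psi_n)\to\cF(\psi)$.

The truncations $(\psi_n-Y)^+$ and $\min\{\psi_n,Y\}$ are bounded in $X$, so they converge weakly to those of $\psi$. Also $\limsup_n\one_{\{\psi_n\ge Y\}}\le\one_{\{\psi\ge Y\}}$ almost everywhere. The last integrand in \eqref{split} is nonnegative, so for every compact $K\subset\Pi$ we obtain
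\[
\liminf_{n\to\infty}\cQ(\psi_n)\ge\|(\psi-Y)^+\|^2+\int_K\Big(y^{-k}|\n\min\{\psi,Y\}|^2-\Lambda y^k\one_{\{\psi\ge Y\}}\Big)dz .
\]
Now let $K$ increase to $\Pi$.
\end{proof}

\section{Existence result on the Poho\v{z}aev set}\label{sec:existence}

We begin with the fiber maps $t\mapsto\cI(\psi_t)$. By \eqref{coercive},
\[
S_\Lambda:=\inf\Big\{\frac{\cQ(\psi)}{\cF(\psi)^\theta}:\psi\in X,\ \cF(\psi)>0\Big\}>0 .
\]
The quotient is invariant under \eqref{scaling}. On $\cM$ we have $2\cF=\theta\cQ>0$.

\begin{lemma}\label{lem:fiber}
If $\cF(\psi)>0$, then $\psi_t\in\cM$ for exactly one $t=t_\psi>0$, and
\[
\cI(\psi_{t_\psi})=\max_{t>0}\cI(\psi_t)=\frac{1-\theta}2\Big(\frac\theta2\Big)^{\frac\theta{1-\theta}}\Big(\frac{\cQ(\psi)}{\cF(\psi)^\theta}\Big)^{\frac1{1-\theta}} .
\]
In particular $c_\Lambda>0$, and $\psi\in\cM$ is a ground state if and only if it attains $S_\Lambda$.
\end{lemma}

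\begin{proof}
By \eqref{scaling}, $\cI(\psi_t)=\frac12t^N\cQ(\psi)-t^{2N-1}\cF(\psi)$ and $t\frac d{dt}\cI(\psi_t)=\cP(\psi_t)$. The derivative vanishes only when $t^{N-1}=\theta\cQ(\psi)/(2\cF(\psi))$, and there it changes sign from positive to negative. Substituting this value of $t$ gives the formula.
\end{proof}

\begin{proposition}\label{prop:minimizer}
There is a ground state in $X^\sharp$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:symm} and a dilation, there are $\psi_n\in X^\sharp$ with $\cF(\psi_n)=1$ and $\cQ(\psi_n)\to S_\Lambda$. They are bounded in $X$ by \eqref{coercive}. By Lemma \ref{lem:compact}, a weak limit $\psi$ of a subsequence lies in $X^\sharp$ and satisfies $\cF(\psi)=1$ and $\cQ(\psi)\le S_\Lambda$. By Lemma \ref{lem:fiber}, $\psi_{t_\psi}$ is a ground state.
\end{proof}

The next lemma takes the place of the statement in \cite{MZ} that constrained minimizers are critical points.

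\begin{lemma}\label{lem:critical}
Let $\psi$ be a ground state. For every $\phi\in X$,
\begin{align}
\cI(\psi)&\le\cI(\phi)+\frac{(\cF(\phi)-\cF(\psi))^2}{\cF(\psi)},\label{quadratic}\\
\cQ(\psi)&\le\cQ(\phi)+4\big(\cF(\psi)-\cF(\phi)\big)^+ .\label{onesided}
\end{align}
\end{lemma}

\begin{proof}
Let $s:=\cF(\phi)/\cF(\psi)$. If $s>0$, we dilate $\phi$ onto $\cM$ and compare with $\psi$. By Lemma \ref{lem:fiber}, this gives $\cQ(\phi)\ge s^\theta\cQ(\psi)$. For $s=0$ this inequality is trivial. Since $2\theta>1$, we have $s^\theta\ge1+2\theta(\sqrt s-1)$. Using $\theta\cQ(\psi)=2\cF(\psi)$, we find
\[
\cQ(\phi)-\cQ(\psi)\ge4\cF(\psi)(\sqrt s-1).
\]
This gives \eqref{onesided}, because $1-\sqrt s\le(1-s)^+$. It also gives
\[
\cI(\phi)-\cI(\psi)\ge-\cF(\psi)(\sqrt s-1)^2\ge-\cF(\psi)(s-1)^2,
\]
which is \eqref{quadratic}.
\end{proof}

\section{Regularity of ground state solutions}\label{sec:regularity}

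In Sections \ref{sec:regularity} and \ref{sec:shape} we fix $0<\Lambda<1$ and a ground state $\psi=\psi_\Lambda\in X^\sharp$, and we put $u:=Y-\psi=Y(1-w)$. Constants may depend on $\Lambda$ and $\psi$. For a disc $B\Subset\Pi$ let
\[
J_B(v):=\int_B\big(y^{-k}|\n v|^2+\Lambda y^k\one_{\{v>0\}}\big)\,dz .
\]
If $v\in u+H^1_0(B)$, then $\cQ(Y-v)-\cQ(\psi)=J_B(v)-J_B(u)$, because $\cL Y=0$. So \eqref{onesided} gives a local inequality for $u$. To obtain estimates that are uniform near the axis, we state it for the rescaled functions
\[
\tilde u(x,y):=y_0^{-k-1}u(x_0+y_0x,\,y_0y),\qquad z_0=(x_0,y_0)\in\Pi .
\]
It reads
\begin{equation}\label{local}
J_B(\tilde u)\le J_B(v)+4y_0^{k+1}\int_By^k(\tilde u^--v^-)^+\,dz\qquad\text{for all }v\in\tilde u+H^1_0(B).
\end{equation}
Let $D_r$ denote the disc with center $(0,1)$ and radius $r$.

\begin{lemma}\label{lem:Lip}
If $y_0\le R$ and $\|\tilde u\|_{H^1(D_{1/2})}\le R$, then $|\n\tilde u|\le C(R)$ in $D_{1/8}$. In particular $u$ is locally Lipschitz in $\Pi$.
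\end{lemma}

\begin{proof}
The constants in this proof depend only on $R$. Let $B_r\subset D_{1/2}$ be a disc of radius $r$. By the Poincar\'e inequality, the last term of \eqref{local} is at most $Cr^2\|\n(\tilde u-v)\|_{L^2(B_r)}$.

Take for $v$ the solution of $\cL v=0$ in $B_r$ with the boundary values of $\tilde u$. Then \eqref{local} gives $\int_{B_r}|\n(\tilde u-v)|^2\le Cr^2$. Together with the interior gradient estimate for $v$, this yields
\[
\int_{B_\rho}|\n\tilde u|^2\le C\Big(\frac\rho r\Big)^2\int_{B_r}|\n\tilde u|^2+Cr^2
\]
for concentric discs with $\rho<r$. The usual iteration gives $\int_{B_r}|\n\tilde u|^2\le Cr$ for all $B_r\subset D_{1/4}$.

Now let $B_r\subset D_{1/4}$ and let $v\in\tilde u+H^1_0(B_r)$ be arbitrary. If $J_{B_r}(v)\le J_{B_r}(\tilde u)$, then $\|\n(\tilde u-v)\|_{L^2(B_r)}\le Cr^{1/2}$. So in every case
\[
J_{B_r}(\tilde u)\le J_{B_r}(v)+Cr^{5/2},
\]
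and Theorem \ref{thm:DEST} applies in $D_{1/4}$.
\end{proof}

From now on $u$ and $w$ are continuous in $\Pi$. We define
\[
E:=\{u<0\},\qquad \Gamma:=\Pi\cap\partial\{u>0\},\qquad f(x):=\sup\{y>0:w(x,y)\ge1\},
\]
with $\sup\emptyset=0$. The set $E$ is nonempty, because $\cF(\psi)>0$. The function $f$ is even and nonincreasing in $|x|$, and $\{u\le0\}=\{0<y\le f(x)\}$. By \eqref{decay}, $f(x)\to0$ as $|x|\to\infty$. The trace of $w$ on $\{x=0\}$ belongs to $L^{2(N+1)/N}(\R^{N+1})$, so $h:=f(0)$ is finite.

\begin{lemma}\label{lem:equation}
\begin{enumerate}[label={\rm(\roman*)}]
\item We have $\cL u=0$ in $\{u>0\}$ and $\cL u=y^k$ in $E$. The set $E$ is the interior of $\{u\le0\}$.
\item The function $w$ is bounded, and $|\n u|\le Cy^k$ in $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\vp\in\cC_0^\infty(\{u\ne0\})$. For small $|t|$, the quantity $\cA(\psi+t\vp)$ is constant and $\cF(\psi+t\vp)$ is affine in $t$. The error term in \eqref{quadratic} is $O(t^2)$, so the first variation of $\cI$ vanishes. This gives the two equations.

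The same argument works for $t>0$ and $\vp\ge0$ supported in the interior of $\{u\le0\}$. It gives $\cL u\ge y^k$ there. By the strong maximum principle, $u<0$ in that interior.

(ii) Let $b:=(h^{k+1}-y^{k+1})^+/(2k+2)$ and $\zeta:=(w-1-b)^+$. Then $\zeta$ vanishes outside $E$. The set $E$ lies in $\{y<h\}$ and has finite measure as a subset of $\R^{N+2}$. Hence $Y\zeta\in X$. For $0<t<1$, the quantity $\cA(\psi-tY\zeta)$ is constant and $\cF(\psi-tY\zeta)$ is affine in $t$. So \eqref{quadratic}, followed by an integration by parts in $y$, gives
\[
\int y^N\n w\cdot\n\zeta\,dz\le(k+1)\int y^{2k+1}\zeta\,dz=\int y^N\n b\cdot\n\zeta\,dz .
\]
Thus $\int y^N|\n\zeta|^2dz\le0$. It follows that $0\le w\le1+b$, and so $|u|\le CY$.

The functions $\tilde u$ are therefore bounded in $D_{3/4}$, uniformly in $z_0$. If $y_0>4h$, then $\cL\tilde u=0$ in $D_{3/4}$, and $\n\tilde u$ is uniformly bounded in $D_{1/8}$. Suppose that $y_0\le4h$. By (i), $\cL\tilde u^+\ge0$ and $\cL\tilde u^-\ge-C$ weakly in $D_{3/4}$. The Caccioppoli inequality bounds $\tilde u$ in $H^1(D_{1/2})$, and Lemma \ref{lem:Lip} bounds $\n\tilde u$ in $D_{1/8}$. Scaling back gives $|\n u|\le Cy^k$.
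\end{proof}

The next two lemmas adapt classical arguments of Alt and Caffarelli \cite{AC} and of Weiss \cite{Wei}.

\begin{lemma}\label{lem:nondeg}
There is $c>0$ such that $\sup_{B_r(z_0)}u^+\ge cy_0^kr$ whenever $z_0\in\Pi\cap\overline{\{u>0\}}$ and $0<r\le y_0/2$.
\end{lemma}

\begin{proof}
For a disc $B_\rho(z)\subset D_{1/2}$ put $\eps(\rho):=\rho^{-1}\sup_{B_\rho(z)}\tilde u^+$. Let $\chi$ be a cut-off function that equals $1$ on $B_{\rho/2}(z)$ and is supported in $B_{3\rho/4}(z)$. For the competitor $v=(1-\chi)\tilde u^+-\tilde u^-$, the last term of \eqref{local} vanishes. With the Caccioppoli inequality for the subsolution $\tilde u^+$, we get
\[
|\{\tilde u>0\}\cap B_{\rho/2}(z)|\le C\int_{B_{3\rho/4}(z)}|\n((1-\chi)\tilde u^+)|^2\le C\eps(\rho)^2\rho^2 .
\]
The local maximum principle gives $\sup_{B_{\rho/4}(z)}\tilde u^+\le C\rho^{-2}\int_{B_{\rho/2}(z)}\tilde u^+$. Hence $\eps(\rho/4)\le C_1\eps(\rho)^3$. If $\eps(\rho)\le C_1^{-1/2}$, then the sequence $\eps(4^{-j}\rho)$ is bounded, and so $\tilde u^+(z)=0$.

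Suppose that $\sup_{D_r}\tilde u^+\le\frac12C_1^{-1/2}r$ for some $r\le1/2$. Then the above applies to every $z\in D_{r/2}$ with $\rho=r/2$. So $u^+$ vanishes near $z_0$, which is a contradiction.
\end{proof}

A \emph{blow-up} of $u$ at $z_0\in\Gamma$ is a locally uniform limit on $\R^2$ of functions $u_j(z):=y_0^{-k}r_j^{-1}u(z_0+r_jz)$ with $r_j\to0$. By Lemma \ref{lem:equation}, blow-ups exist and are globally Lipschitz.

\begin{lemma}\label{lem:blowup}
At every $z_0\in\Gamma$, some blow-up has the form
\begin{equation}\label{twoplane}
\alpha(z\cdot\nu)^+-\beta(z\cdot\nu)^-,\qquad |\nu|=1,\quad \alpha>0,\quad\beta\ge0,\quad\alpha^2-\beta^2=\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
Let $u_0=\lim u_j$ be a blow-up. By Lemma \ref{lem:nondeg}, $u_0^+\not\equiv0$. We claim that in every disc $B$ the function $u_0$ minimizes
\[
J^0_B(v):=\int_B\big(|\n v|^2+\Lambda\one_{\{v>0\}}\big)
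\]
among functions with its own boundary values. Let $v\in u_0+H^1_0(B)$ and $\chi\in\cC^\infty_0(B)$ with $0\le\chi\le1$. Put $v_j:=v+(1-\chi)(u_j-u_0)$. Rescaling \eqref{local} gives $J^0_B(u_j)\le J^0_B(v_j)+o(1)$. Since $u_j\to u_0$ uniformly and weakly in $H^1(B)$,
\[
\limsup_{j\to\infty}\int_B\big(|\n v_j|^2-|\n u_j|^2\big)\le\int_B\big(|\n v|^2-|\n u_0|^2\big).
\]
Moreover, $\one_{\{v_j>0\}}\le\one_{\{v>0\}}+\one_{\{\chi<1\}}$ and $\one_{\{u_0>0\}}\le\liminf_j\one_{\{u_j>0\}}$. Therefore
\[
J^0_B(u_0)\le J^0_B(v)+\Lambda|B\cap\{\chi<1\}|,
\]
and the claim follows.

Compare $u_0$ in $B_r=B_r(0)$ with the one-homogeneous extension of its boundary values. For almost every $r$ this gives Weiss's inequality
\[
\frac d{dr}\Big(r^{-2}J^0_{B_r}(u_0)-r^{-3}\int_{\partial B_r}u_0^2\Big)\ge r^{-4}\int_{\partial B_r}(z\cdot\n u_0-u_0)^2 .
\]
The expression in parentheses on the left is bounded. Hence $\int_{B_1}|z|^{-4}(z\cdot\n u_0-u_0)^2<\infty$, and any subsequential limit $u_1$ of $u_0(r\,\cdot)/r$ as $r\to0$ is one-homogeneous. By a diagonal argument, $u_1$ is again a blow-up of $u$. So it is a minimizer and $u_1^+\not\equiv0$.

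A minimizer is harmonic in its positivity set and in the interior of the complement of that set. By homogeneity, each component of $\{u_1>0\}$ is a half-plane. There cannot be two components, since harmonic replacement in $B_1$ would then lower $J^0_{B_1}$. Thus $u_1=\alpha(z\cdot\nu)^+-\beta(z\cdot\nu)^-$ with $\alpha>0$ and $\beta\ge0$. Stationarity of $J^0_B$ under domain variations gives $\alpha^2-\beta^2=\Lambda$.
\end{proof}

\begin{proposition}\label{prop:smooth}
The set $\Gamma$ is locally a smooth curve, with $\{u>0\}$ on one side and $E$ on the other. The function $u$ is smooth up to $\Gamma$ from each side, and $|\n u^+|^2-|\n u^-|^2=\Lambda y^{2k}$ on $\Gamma$.
\end{proposition}

\begin{proof}
The function $U:=\Lambda^{-1/2}y^{-k}u$ is locally Lipschitz. By Lemma \ref{lem:equation}, in $\{U>0\}$ and in the interior of $\{U\le0\}$ it is a classical solution of
\[
\Delta U=g:=\Lambda^{-1/2}y^k\one_E-k\,\partial_y(U/y).
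\]
The function $g$ is locally bounded in $\Pi$, and it is continuous in each of these two sets.

We check the free boundary condition in the viscosity sense of Appendix \ref{app}. Let $z_0\in\Gamma$. By Lemma \ref{lem:blowup}, along some sequence $r_j\to0$,
\[
U_j:=r_j^{-1}U(z_0+r_j\,\cdot)\to\alpha(z\cdot\nu)^+-\beta(z\cdot\nu)^-,\qquad\text{where now }\alpha^2-\beta^2=1 .
\]
Along the same sequence, the rescalings of a test function converge to $\alpha'(z\cdot\nu')^+-\beta'(z\cdot\nu')^-$, where $\alpha',\beta'\ge0$ are its two normal slopes at $z_0$. If it touches $U$ from below, then either $\alpha'=0$, or $\nu'=\nu$, $\alpha'\le\alpha$ and $\beta'\ge\beta$. In both cases $\alpha'^2-\beta'^2\le1$. If it touches $U$ from above, then $\nu'=\nu$, $\alpha'\ge\alpha$ and $\beta'\le\beta$. Hence $\alpha'^2-\beta'^2\ge1$.

Let $\delta>0$. For large $j$ we have $U_j>0$ on $B_1\cap\{z\cdot\nu\ge\delta\}$, by uniform convergence. We also have $U_j\le0$ on $B_1\cap\{z\cdot\nu\le-\delta\}$, by Lemma \ref{lem:nondeg}. The Lipschitz constants of the $U_j$ are bounded, and the right sides of their equations tend to zero. By Theorem \ref{thm:DFS}(i), $\Gamma$ is a $\cC^{1,\gamma}$ graph near $z_0$ that separates $\{u>0\}$ from $E$.

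Suppose that $\Gamma$ is of class $\cC^{m+1,\gamma}$ near $z_0$ for some $m\ge0$. By the Schauder estimates for the Dirichlet problem, $u$ is $\cC^{m+1,\gamma}$ up to $\Gamma$ from each side. So on each side $g$ is the restriction of a $\cC^{m,\gamma}$ function. Theorem \ref{thm:DFS}(ii) then shows that $\Gamma$ is of class $\cC^{m+2,\gamma'}$ near $z_0$. By induction, and since $z_0$ is arbitrary, $\Gamma$ is smooth and so is $u$ on each side. The jump condition now follows from \eqref{twoplane}.
\end{proof}

\section{Qualitative properties of ground state solutions}\label{sec:shape}

\begin{proposition}\label{prop:graph}
The function $f$ is continuous, and $\{f>0\}=(-a,a)$ for some $a\in(0,\infty]$. Moreover, $\Gamma$ is the graph of $f$ over $(-a,a)$, the function $f$ is smooth there, and $f'<0$ on $(0,a)$.
\end{proposition}

\begin{proof}
Let $w_{\rm out}$ and $w_{\rm in}$ be the restrictions of $w$ to $\{u>0\}$ and to $E$. On $\Gamma$ we have $w=1$ and
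\begin{equation}\label{jumpw}
|\n w_{\rm out}|^2-|\n w_{\rm in}|^2=(k+1)^2\Lambda y^{-2}.
\end{equation}
Suppose that $\tau$ is tangent to $\Gamma$ at $z_0$, where either $\tau=(0,1)$, or $\tau=(1,0)$ and $x_0>0$. Let $\Omega:=\{u>0\}$ in the first case and $\Omega:=\{u>0,\ x>0\}$ in the second. The set $\Omega$ is connected. The function $\zeta:=-\partial_\tau w$ is nonnegative in $\Omega$, and also in $E$ near $z_0$. It vanishes at $z_0$ from both sides.

In $\Omega$ we have $\Delta_\xi\zeta=Ny^{-2}\zeta$ in the first case and $\Delta_\xi\zeta=0$ in the second. If $\zeta$ vanished identically in $\Omega$, then $w$ would be constant there along rays of direction $\tau$. By \eqref{decay} it would vanish in $\Omega$, although $w(z_0)=1$. Hence $\zeta>0$ in $\Omega$ by the strong maximum principle.

Let $\nu$ be the normal at $z_0$ that points into $\Omega$. At $z_0$, Hopf's lemma gives $\partial_\nu\zeta_{\rm out}>0$, and clearly $\partial_\nu\zeta_{\rm in}\le0$. Also $\partial_\nu w_{\rm out}<0$ and $\partial_\nu w_{\rm in}\le0$. On each side we have $\partial_\tau|\n w|^2=-2\,\partial_\nu w\,\partial_\nu\zeta$ at $z_0$. So the left side of \eqref{jumpw} has a positive derivative along $\Gamma$ in the direction $\tau$. The right side does not, which is a contradiction.

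Thus $\Gamma$ has no vertical tangent, and it has no horizontal tangent in $\{x>0\}$. A discontinuity of $f$ would put a vertical segment into $\Gamma$, so $f$ is continuous. The remaining assertions follow from Proposition \ref{prop:smooth} and the monotonicity of $f$.
\end{proof}

It remains to exclude an infinitely long thin eddy. Along such an eddy the outer speed would be close to $1$ and the inner speed close to $0$, which is incompatible with $\Lambda<1$. We make this precise with barriers.

\begin{proposition}\label{prop:bounded}
We have $a<\infty$.
\end{proposition}

\begin{proof}
Suppose that $a=\infty$. Fix $\kappa\in(0,\frac12)$ with $(1-2\kappa)^2-\kappa^2>\Lambda$. Put $\delta:=\kappa/12$ and $C_1:=1+2\delta^{-2}\|w\|_\infty$. Consider a rectangle $(x_0-1,x_0+1)\times(0,1)$, and translate the coordinates so that it becomes $D:=(-1,1)\times(0,1)$. By \eqref{decay}, we can take $x_0$ so large that
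\begin{equation}\label{far}
Y\le\min\Big\{\frac{\delta^2}2,\frac\kappa{C_1}\Big\}\ \text{ on }\overline E\cap\overline D,\qquad\quad w<\kappa\ \text{ on }\overline D\cap\{Y\ge\delta^2\}.
\end{equation}
For $s>0$ define
\[
\sigma_s:=Y-\delta^2x^4-s,\qquad P_s:=(1-2\kappa+\kappa y)\sigma_s,\qquad K_s:=\overline D\cap\{\sigma_s\ge0\}.
\]
We have $\cL\sigma_s=-12\delta^2x^2y^{-k}$. On $K_s$ we have $\delta x^2\le y^k$ and $\sigma_s\le Y$. Hence
\begin{equation}\label{subsol}
\cL P_s=(1-2\kappa+\kappa y)\cL\sigma_s+\kappa\big(2-k\sigma_sy^{-k-1}\big)\ge-12\delta+\frac32\kappa>0\qquad\text{on }K_s .
\end{equation}
In all of $D$ we also have
\begin{equation}\label{subsol2}
\cL(Y\sigma_s)=2y^k+Y\cL\sigma_s\ge y^k .
\end{equation}

Consider the numbers $s>0$ for which $u\le P_s$ at some point of $K_s$. Every small $s$ has this property, since $E$ meets the line $x=0$. For $s>1$ the set $K_s$ is empty. By compactness there is a largest such $s$. We fix it, together with a point $z_1\in K_s$ at which $u\le P_s$. By maximality,
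\begin{equation}\label{above}
u\ge P_s>0\qquad\text{on }\overline D\cap\{\sigma_s>0\}.
\end{equation}
On $K_s\cap\partial D$ we have $Y\ge\delta^2$, and so $u>(1-\kappa)Y\ge P_s$ by \eqref{far}. Thus $z_1\in D$, and $u(z_1)=P_s(z_1)$ by \eqref{above} and continuity. If $\sigma_s(z_1)>0$, then $u-P_s$ has a local minimum at $z_1$. This is impossible, since $\cL(u-P_s)<0$ there by \eqref{subsol}. Hence $\sigma_s(z_1)=0$ and $z_1\in\Gamma$. Now \eqref{above} gives
\begin{equation}\label{outer}
|\n u^+(z_1)|\ge(1-2\kappa)|\n\sigma_s(z_1)| .
\end{equation}

Next let $G:=u-C_1Y\sigma_s$ in $E\cap D$. By \eqref{subsol2}, $\cL G\le0$. On the axis $G=0$. On $\Gamma\cap\overline D$ we have $G\ge0$, because $\sigma_s\le0$ there by \eqref{above}. On the parts of the sides $x=\pm1$ that lie in $\overline E$, we have $u\ge-\|w\|_\infty Y$ and, by \eqref{far}, $\sigma_s\le-\delta^2/2$. So $G\ge0$ there too. The top of $D$ does not meet $\overline E$. By the maximum principle, $G\ge0$ in $E\cap D$. Since $G(z_1)=0$,
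\[
|\n u^-(z_1)|\le C_1Y(z_1)|\n\sigma_s(z_1)|\le\kappa|\n\sigma_s(z_1)| .
\]
We combine this with \eqref{outer}, the jump condition, and $|\n\sigma_s|\ge y^k$. The result is $\Lambda\ge(1-2\kappa)^2-\kappa^2$, contrary to the choice of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
The case $\Lambda\ge1$ is Corollary \ref{cor:nonexistence}. Let $0<\Lambda<1$. By Lemma \ref{lem:fiber} and Proposition \ref{prop:minimizer}, the level $c_\Lambda$ is positive and is attained in $X^\sharp$. Lemma \ref{lem:equation} and Propositions \ref{prop:smooth}, \ref{prop:graph} and \ref{prop:bounded} give every property of a Sadovskii flow except the condition at infinity.

The bounded function $w$ is harmonic outside a compact subset of $\R^{N+2}$, the axis being removable, and it belongs to $L^q(\R^{N+2})$. Hence $w=O(|\xi|^{-N})$ and $\n w=O(|\xi|^{-N-1})$. Since
\begin{equation}\label{velocity}
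V=\Big(1-w-\frac{yw_y}{k+1},\ \frac{yw_x}{k+1}\Big),
\end{equation}
we obtain $V=(1,0)+O(|z|^{-N})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
(i) Only the cusp remains to be proved. In Lemma \ref{lem:endpoint} we have $\ell>0$, while $W=0$ in $E$. By \eqref{endpoint}, the set $E$ has density zero at $(a,0)$ as a subset of $\R^{N+2}$. Since $f$ decreases, $E$ contains the rectangle
\[
(a-2\rho,a-\rho)\times\big(0,\min\{f(a-\rho),\rho\}\big)
\]
for small $\rho$. Hence $f(a-\rho)=o(\rho)$.

(ii) The bound and the decay of $V$ were proved above. Away from the sheet and the axis we have $\operatorname{div}V=0$ and
\[
(V\cdot\n)V=\n\tfrac12|V|^2-y^{-k}(\cL u)\n u=-\n p .
\]
Near a point of the axis other than $(\pm a,0)$, either $w$ or $w+Y/2$ is bounded and harmonic off the axis in $\R^{N+2}$, and hence smooth. By \eqref{velocity}, $V$ and $p$ are Lipschitz near such a point, so the equations hold there. On the sheet, $V$ is tangential from both sides, and $p$ is continuous by the jump condition. Thus the equations hold in the sense of distributions away from the two cusps. Two points are removable, because $V$ and $p$ are bounded.

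Finally, the velocities on the two sides of the sheet have the same direction. Their moduli differ by $\Lambda/(|V_{\rm out}|+|V_{\rm in}|)\ge\Lambda/(2\|V\|_\infty)$.
\end{proof}

\section{The limits $\Lambda\to1$ and $\Lambda\to0$}\label{sec:limits}

\begin{proof}[Proof of Theorem \ref{thm:limits}]
(i) Let $h:=\max f=f(x_1)$, and let $W$ and $\ell$ be as in Lemma \ref{lem:endpoint}. The function $1-W$ is positive and superharmonic in $\R^{N+2}$. It equals $1$ on the flat ball $\{x=x_1,\ |\xi'|\le h\}$, so it dominates the capacitary potential of this ball. The ball has capacity $ch^N$, and it lies within distance $2a+h$ of $(a,0)$. Therefore
\[
c\Big(\frac h{2a+h}\Big)^N\le1-\ell\le1-\sqrt\Lambda\le1-\Lambda .
\]

(ii) Write $\psi_n:=\psi_{\Lambda_n}\in X^\sharp$. By \eqref{coercive}, $(1-\Lambda)S_0\le S_\Lambda\le S_0$. A ground state satisfies $2\cF=\theta\cQ=\theta S_\Lambda\cF^\theta$. Hence
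\[
\cF(\psi_n)\to F_0:=(\theta S_0/2)^{1/(1-\theta)},\qquad \|\psi_n\|^2\to S_0F_0^\theta .
\]
Along a subsequence, $\psi_n\rightharpoonup\psi$. Lemma \ref{lem:compact} gives $\cF(\psi)=F_0$, and so $\|\psi\|^2\ge S_0F_0^\theta$. Thus the convergence is strong, and $\psi$ is a ground state for $\Lambda=0$.

Let $\vp\in\cC_0^\infty(\Pi)$ and $t\in\R$. By \eqref{quadratic} and the convexity of $\cF$,
\[
-Ct^2\le\cI(\psi+t\vp)-\cI(\psi)\le t\int\big(y^{-k}\n\psi\cdot\n\vp-y^k\one_{\{\psi>Y\}}\vp\big)dz+Ct^2 .
\]
So the integral vanishes, which is the weak form of the equation. For $N=3$, Amick and Fraenkel \cite{AF} proved that every nonzero weak solution in $X$ is Hill's vortex, up to a translation in $x$.
\end{proof}

\appendix

\section{Two regularity theorems for two-phase problems}\label{app}

We state the quoted results in the plane and in the form in which they are used. Here $B_r$ is the disc of radius $r$ centered at the origin. The first result is the two-phase Lipschitz theorem of David, Engelstein, Smit Vega Garcia and Toro.

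\begin{theorem}[\cite{DEST}]\label{thm:DEST}
Let $\mu_1$ be H\"older continuous in $B_1$ and bounded between positive constants, and let $\mu_2\ge0$ be bounded and measurable. Put $J_B(v):=\int_B(\mu_1|\n v|^2+\mu_2\one_{\{v>0\}})$. Let $K,\gamma>0$. Suppose that $U\in H^1(B_1)$ satisfies
\[
J_B(U)\le J_B(v)+Kr^{2+\gamma}
\]
for every disc $B\Subset B_1$ of radius $r$ and every $v\in U+H^1_0(B)$. Then $U$ is Lipschitz in $B_{1/2}$. Its Lipschitz constant is bounded in terms of $K$, $\gamma$, the bounds for $\mu_1$ and $\mu_2$, and an upper bound for $\|U\|_{H^1(B_1)}$.
\end{theorem}

For the second result, let $U$ be Lipschitz in $B_1$. Let $\Omega^+:=\{U>0\}$, let $\Omega^-$ be the interior of $\{U\le0\}$, and let $F(U):=B_1\cap\partial\Omega^+$. Let $g$ be bounded, and continuous in $\Omega^+\cup\Omega^-$. One calls $U$ a \emph{viscosity solution} of
\begin{equation}\label{DFS}
\Delta U=g\ \text{ in }\Omega^+\cup\Omega^-,\qquad |\n U^+|^2-|\n U^-|^2=1\ \text{ on }F(U)
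\end{equation}
if the equation holds in $\Omega^+\cup\Omega^-$ and the following is true. Let $v$ be a continuous test function near $z_0\in F(U)$, such that $F(v)$ is a $\cC^2$ curve through $z_0$ and $v$ is $\cC^2$ up to this curve in each of its two phases. If $v$ touches $U$ from below at $z_0$, then $|\n v^+|^2-|\n v^-|^2\le1$ at $z_0$. If $v$ touches $U$ from above, then the reverse inequality holds.

\begin{theorem}[De Silva, Ferrari and Salsa]\label{thm:DFS}
Let $U$ be a Lipschitz viscosity solution of \eqref{DFS} with $0\in F(U)$. Suppose that, for some unit vector $\nu$,
\[
U>0\ \text{ in }B_1\cap\{z\cdot\nu>\delta\},\qquad U\le0\ \text{ in }B_1\cap\{z\cdot\nu\le-\delta\}.
\]
\begin{enumerate}[label={\rm(\roman*)}]
\item {\rm\cite{DFS1}} If $\delta$ is small enough in terms of bounds for $\|\n U\|_\infty$ and $\|g\|_\infty$, then $F(U)\cap B_{1/2}$ is a $\cC^{1,\gamma}$ graph in the direction $\nu$, for some $\gamma>0$.
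\item {\rm\cite{DFS2}} Suppose in addition that $g$ agrees in $\Omega^\pm$ with functions $g_\pm\in\cC^{m,\gamma}(B_1)$, where $m\ge0$ and $\gamma\in(0,1)$. If $\delta$ is small enough also in terms of $\gamma$ and of bounds for the norms of $g_\pm$, then $F(U)\cap B_{1/2}$ is of class $\cC^{m+2,\gamma'}$ for some $\gamma'>0$.
\end{enumerate}
\end{theorem}

\end{document}
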